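\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Exp}{Exp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm d}

\title{A $9/7$-Approximation for Unrelated Machine Scheduling\\ with Machine-Dependent Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimizing total weighted completion time on unrelated machines, where both the size and the weight of a job may depend on its machine. We give a randomized approximation algorithm with ratio $9/7<1.286$. The best previous ratio for this problem is $1.387$ [Harris, Li, Raju and Valieva 2026]. Our ratio also improves on the $1.3168+\eps$ of [Tong and Xu 2026], which applies only when weights do not depend on the machine. The main ingredient is a dependent rounding scheme that does not divide jobs into groups or size classes. It directly bounds the variance of the load of every prefix of every machine's Smith order. The analysis needs no computer assistance.
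\end{abstract}

\section{Introduction}

In unrelated machine scheduling, a set $J$ of jobs must be processed without preemption on a set $M$ of machines, and job $j$ takes time $p_{ij}$ on machine $i$. If $j$ runs on $i$ and completes at time $C_j$, it costs $w_{ij}C_j$. The goal is to minimize the total cost. When $w_{ij}=w_j$ for all $i$, this is the classical problem $R||\sum_j w_jC_j$. We call that the \emph{standard} version, and we call the problem with arbitrary $w_{ij}$ the \emph{general} version.

For a long time the two versions had the same best known ratio, because the algorithms made no use of the difference. This is true in particular of the $1.45$-approximation of Im and Li~\cite{IL23}. The most recent improvements, however, depend on the weights being machine-independent. In this paper we give one algorithm that improves on both lines of work.

\subsection{Previous Work}

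\noindent{\bf The General Version.}\ Already the standard version is APX-hard~\cite{HSW01}. Rounding a fractional assignment independently for each job gives ratio $1.5$, or $1.5+\eps$, depending on the relaxation~\cite{SS02,SS99,Sku01}. Bansal, Srinivasan and Svensson~\cite{BSS21} were the first to go below $1.5$. They form groups of jobs on each machine and round so that two jobs in one group are \emph{strongly} negatively correlated. Better groupings and better rounding schemes then gave $1.5-1/6000$ (Li~\cite{Li20}), $1.488$ (Im and Shadloo~\cite{IS20}), $1.45$ (Im and Li~\cite{IL23}) and $1.398$ (Harris~\cite{Har25}). Harris, Li, Raju and Valieva~\cite{HLRV26} recently reached $1.387$, a figure obtained by numerical optimization. All of these ratios hold for the general version; see the table in~\cite{HLRV26}.

\medskip
\noindent{\bf The Standard Version.}\ Li~\cite{Li25} obtained $1.36+\eps$ by iterative rounding. He interchanges sizes and weights, so that each job has one size on all machines, and then rounds each size class separately. Tong and Xu~\cite{TX26} sharpened the analysis of this algorithm to $1.3168+\eps$. Both proofs are computer-assisted. Neither applies to the general version, in which there are no size classes common to all machines.

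\subsection{Our Results}

\begin{theorem}[Sections~\ref{sec:rounding}--\ref{sec:analysis}]\label{thm:main}
There is a randomized polynomial-time $9/7$-approximation algorithm for minimizing total weighted completion time on unrelated machines, even if the weights depend on the machines.
\end{theorem}

The ratio bounds the expected cost. As is customary for rounding with continuous random variables, we count arithmetic on real numbers and sampling from explicit one-dimensional distributions as elementary operations. Table~\ref{tab:ratios} compares the theorem with earlier results.

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c|c|c|c|c}
 & \cite{IL23} & \cite{Har25} & \cite{HLRV26} & \cite{Li25} & \cite{TX26} & This paper\\
\hline\hline
General version & $1.45$ & $1.398$ & $1.387$ & -- & -- & $9/7<1.286$\\
\hline
Standard version & $1.45$ & $1.398$ & $1.387$ & $1.36+\eps$ & $1.3168+\eps$ & $9/7<1.286$
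\end{tabular}
\caption{Approximation ratios for total weighted completion time.}\label{tab:ratios}
\end{table}

Our rounding also applies to the time-indexed ``rectangle LP'' used in~\cite{Li20,IS20,IL23}.

\begin{theorem}[Appendix~\ref{app:rectangle}]\label{thm:gap}
The integrality gap of the rectangle LP is at most $1.285$, even if the weights depend on the machines.
\end{theorem}

A natural target for the general version is $(1+\sqrt2)/2\approx1.207$. Kalaitzis, Svensson and Tarnawski~\cite{KST17} achieve this ratio, up to $\eps$, when all jobs on a machine have the same ratio of weight to size. We do not reach this target, and we do not claim that $9/7$ is optimal.

\subsection{Our Techniques}

Sort the jobs on a machine by nonincreasing Smith ratio $w_{ij}/p_{ij}$. The cost of the machine is a nonnegative combination of the squared loads of the prefixes of this order, plus a linear term. This identity is also used in~\cite{BSS21,Li25,TX26}. If the rounding preserves marginals, its only loss is therefore the \emph{variance} of the prefix loads. We bound these variances directly, for all prefixes at once. This avoids the loss that a grouping suffers when two similar jobs fall in different groups.

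We use exponential clocks. Each pair $ij$ receives an exponential random variable whose rate is the fraction $x_{ij}$ of job $j$ assigned to $i$. Each job goes to the machine with the smallest clock. A machine may correlate its own clocks, as long as the correlation is negative. This framework is due to Harris~\cite{Har25}. It is also used in~\cite{HLRV26}, and Huang, Patton, Yang and Zhao~\cite{HPYZ26} develop it for online problems. We add two ideas to it.

First, a machine correlates its clocks with the aim of keeping its expected prefix loads constant. A clock, once drawn, changes the expected size that its job contributes to the machine. We make these changes cancel in pairs, moving along the Smith order. In every prefix, only the last undecided job is left uncancelled. The pairing step is ordered pivotal sampling~\cite{DT98,Sri01,Cha12}, in the weighted form that preserves one linear constraint (see, e.g.,~\cite{BPRST17}). To apply it to continuous variables, we write their distributions as mixtures of two-point distributions, as in the Skorokhod embedding~\cite{Dur19}.

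Second, the machines draw their clocks one after another, and each sees the clocks drawn before its turn. A machine then wastes no effort on outcomes that an earlier machine has already ruled out. The order of the machines is either a fixed order or its reverse. The analysis of a pair $ij$ depends only on how much of $j$ is assigned before $i$ and how much after $i$, and it has a closed form.

On the side of the relaxation, we bound a squared load from below by comparing the load with a level $h$. Tong and Xu~\cite{TX26} derive this inequality from the configuration LP. We take it as the constraint of a polynomial-size LP.

\subsection{Other Related Work}

Feng, Hu and Li~\cite{FHL26} treat the case of uniform Smith ratios by convex programming. Negatively correlated rounding has also led to progress in online matching and online load balancing; see~\cite{HLRV26,HPYZ26}. We refer to~\cite{IL23} for release times, special machine environments and other objectives.

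\subsection{Organization of the Paper}

Section~\ref{sec:rounding} presents and analyzes the rounding scheme. Section~\ref{sec:algorithm} describes the scheduling algorithm, and Section~\ref{sec:analysis} proves Theorem~\ref{thm:main}. Appendix~\ref{app:estimates} contains the elementary estimates needed in Section~\ref{sec:rounding}, and Appendix~\ref{app:rectangle} proves Theorem~\ref{thm:gap}. Throughout, $(z)_+=\max\{z,0\}$, and $\Exp(x)$ is the exponential distribution with rate $x$. A variable with distribution $\Exp(0)$ equals $\infty$.

\section{Rounding Algorithm with Small Prefix Variance}\label{sec:rounding}

The input of the rounding scheme is as follows. Every machine $i\in M$ has a totally ordered set $J_i\subseteq J$ of jobs and a size $p_{ij}\in(0,\infty)$ for each $j\in J_i$. A \emph{prefix} of $i$ is an initial segment of $J_i$. We are also given a \emph{fractional assignment}: a vector $x\in[0,1]^{M\times J}$ with $\sum_i x_{ij}=1$ for every $j$, and $x_{ij}=0$ for $j\notin J_i$. For $t\ge0$ define
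\begin{equation}\label{eq:phi}
\phi(t):=\max\{1.086-0.9t,\;\; 0.965-0.7t,\;\; 0.717-0.39t,\;\; 0.6-0.26t,\;\; 0.34\}.
\end{equation}

\begin{theorem}\label{thm:rounding}
There is an efficient randomized algorithm that assigns each job to one machine with the following properties, where $X_{ij}$ indicates that $j$ is assigned to $i$.
\begin{enumerate}[label=\textup{(\ref*{thm:rounding}\alph*)},leftmargin=*]
\item\label{prop:marginal} {\bf (Marginal Probabilities)} $\E X_{ij}=x_{ij}$ for all $i$ and $j$.
\item\label{prop:negative} {\bf (Non-Positive Correlation)} $\E[X_{ij}X_{ij'}]\le x_{ij}x_{ij'}$ for all $i$ and all $j\ne j'$.
\item\label{prop:variance} {\bf (Prefix Variance)} For every machine $i$, every prefix $P$ of $i$ and every $y\ge0$,
\[
\Var\Big(\sum_{j\in P}p_{ij}X_{ij}\Big)\le y^2+\sum_{j\in P}x_{ij}\,p_{ij}^2\,\phi\Big(\frac{2y}{p_{ij}}\Big).
\]
\end{enumerate}
\end{theorem}

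Under independent rounding, job $j$ adds $x_{ij}(1-x_{ij})p_{ij}^2$ to the variance. In Property~\ref{prop:variance}, after a single payment of $y^2$, a job of size at most $2y$ adds only $0.34\,x_{ij}p_{ij}^2$. The algorithm does not depend on $y$, so $y$ can be chosen separately for each prefix.

\subsection{Sketch of Rounding Algorithm}

Fix a machine $i$ and a prefix $P$, and follow the expected load of $P$ as the machines draw their clocks. It is a martingale with one step per machine, so its variance is the sum of the variances of the steps.

When another machine draws its clocks, a larger clock makes the job more likely to go to $i$. Those clocks are negatively correlated. Hence the step has no more variance than it would have with independent clocks.

When $i$ draws its own clocks, it can do much better. Suppose for the moment that each job's expected contribution can jump to only two values. Take the first two undecided jobs. Move their contributions randomly in opposite directions, keeping the sum fixed, until one of them reaches one of its two values. Then repeat. The expected load of $P$ stays constant until $P$ has just one undecided job. So this step costs the remaining variance of one job, however many jobs $P$ contains.

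The more of a job's randomness is resolved in the step of $i$, the more $i$ saves. Late machines resolve more of it than early ones, and reversing the order with probability $1/2$ evens this out.

\subsection{Formal Description of Rounding Algorithm}

We first describe a subroutine. Its input is a sequence $\nu_1,\dots,\nu_n$ of probability distributions with bounded support in $[0,\infty)$. Let $v_j$ be the mean of $\nu_j$. Its output is a random vector $(Y_1,\dots,Y_n)$.

\medskip
\noindent{\bf Procedure \textsc{Couple}.}
\begin{enumerate}[leftmargin=*]
\item Independently for each $j$, choose endpoints $A_j\le v_j\le B_j$ as follows. Draw $W$ from $\nu_j$.
\begin{itemize}
\item If $W=v_j$, let $A_j=B_j=v_j$.
\item If $W>v_j$, let $B_j=W$, and draw $A_j$ from the distribution proportional to $(v_j-a)_+\,\nu_j(\mathrm da)$.
\item If $W<v_j$, let $A_j=W$, and draw $B_j$ from the distribution proportional to $(b-v_j)_+\,\nu_j(\mathrm db)$.
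\end{itemize}
\item Set $z_j=v_j$ for all $j$. Call $j$ \emph{undecided} if $A_j<z_j<B_j$. While there are at least two undecided indices, let $j<j'$ be the first two, and put
\[
u=\min\{B_j-z_j,\;z_{j'}-A_{j'}\},\qquad d=\min\{z_j-A_j,\;B_{j'}-z_{j'}\}.
\]
With probability $d/(u+d)$, add $(u,-u)$ to $(z_j,z_{j'})$. Otherwise add $(-d,d)$.
\item If an undecided index $j$ remains, set $z_j=B_j$ with probability $(z_j-A_j)/(B_j-A_j)$, and set $z_j=A_j$ otherwise. Output $Y_j=z_j$ for all $j$.
\end{enumerate}
Each iteration decides at least one index, so there are at most $n$ iterations. The rounding algorithm itself has three steps.

\medskip
\noindent{\bf Step 1: Ordering the Machines.}\ Fix an arbitrary order of $M$, and reverse it with probability $1/2$. Name the machines $1,\dots,m$ in the resulting order. For each pair $ij$, let
\[
b_{ij}=\sum_{k<i}x_{kj},\qquad r_{ij}=\sum_{k>i}x_{kj}.
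\]
Thus $b_{ij}+x_{ij}+r_{ij}=1$, and reversing the order interchanges $b_{ij}$ and $r_{ij}$.

\medskip
\noindent{\bf Step 2: Drawing the Clocks.}\ For $i=1,\dots,m$ in turn, we draw the clocks $T_{ij}$ of machine $i$, using fresh randomness. If $x_{ij}=0$, set $T_{ij}=\infty$. For each job $j$ with $x_{ij}>0$, let $R_{ij}=\min_{k<i}T_{kj}$, where the empty minimum is $\infty$. Define the nonincreasing function
\[
g_{ij}(\tau)=p_{ij}\cdot\one[\tau<R_{ij}]\cdot e^{-r_{ij}\tau},\qquad \tau\ge0.
\]
This is the expected size that $j$ contributes to $i$ if $T_{ij}=\tau$. Let $\nu_{ij}$ be the distribution of $g_{ij}(T)$ for $T\sim\Exp(x_{ij})$. Run \textsc{Couple} on these distributions, listed in the order of $J_i$, and let $Y_{ij}$ be the outputs.

Then, independently for each $j$, draw $T_{ij}$ from $\Exp(x_{ij})$ conditioned on $g_{ij}(T_{ij})=Y_{ij}$. Explicitly:
\begin{itemize}
\item if $Y_{ij}=0$, we condition on $T_{ij}\ge R_{ij}$;
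\item if $Y_{ij}>0$ and $r_{ij}=0$, we condition on $T_{ij}<R_{ij}$;
\item otherwise $T_{ij}=\ln(p_{ij}/Y_{ij})/r_{ij}$.
\end{itemize}
Every distribution used here has an elementary distribution function and can be sampled by inversion.

\medskip
\noindent{\bf Step 3: Assigning the Jobs.}\ Assign each job $j$ to the machine $i$ with the smallest $T_{ij}$.

\subsection{Analysis of Rounding Algorithm}

We begin with the subroutine.

\begin{lemma}\label{lem:couple}
The output of \textsc{Couple} satisfies the following.
\begin{enumerate}[label=\textup{(\ref*{lem:couple}\alph*)},leftmargin=*]
\item\label{couple:law} $Y_j$ has distribution $\nu_j$.
\item\label{couple:neg} If $j\ne j'$, and the bounded functions $f,f'$ are both nondecreasing or both nonincreasing, then $\Cov(f(Y_j),f'(Y_{j'}))\le0$.
\item\label{couple:var} For every $\ell\le n$ and $y\ge0$, we have $\Var\big(\sum_{j\le\ell}Y_j\big)\le y^2+\sum_{j\le\ell}\E\big[Y_j(Y_j-2y)_+\big]$.
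\end{enumerate}
\end{lemma}

\begin{proof}
Given all the endpoints, the vector $z$ is a martingale, and it ends with $Y_j\in\{A_j,B_j\}$. So the conditional distribution of $Y_j$ is the distribution on $\{A_j,B_j\}$ with mean $v_j$. In particular, it depends only on $(A_j,B_j)$.

We prove~\ref{couple:law}, dropping the index $j$. We may assume that $\nu$ is not a point mass. Let $\kappa=\int(b-v)_+\,\nu(\mathrm db)=\int(v-a)_+\,\nu(\mathrm da)>0$. On $a<v<b$, the pair $(A,B)$ has distribution
\[
\frac{(v-a)+(b-v)}{\kappa}\,\nu(\mathrm da)\,\nu(\mathrm db)=\frac{b-a}{\kappa}\,\nu(\mathrm da)\,\nu(\mathrm db).
\]
Given this pair, $Y=b$ with probability $(v-a)/(b-a)$. Integrating over $a$ shows that the distribution of $Y$ agrees with $\nu$ above $v$. By symmetry it agrees with $\nu$ below $v$, and so it equals $\nu$.

For~\ref{couple:neg}, condition on the endpoints. In any one move, the product of the changes of $z_j$ and $z_{j'}$ is at most $0$. Thus $z_jz_{j'}$ is a supermartingale, and the conditional covariance of $Y_j$ and $Y_{j'}$ is at most $0$. On two points, $f$ and $f'$ coincide with affine functions whose slopes have a nonnegative product. So the conditional covariance of $f(Y_j)$ and $f'(Y_{j'})$ is also at most $0$. Their conditional means are functions of $(A_j,B_j)$ and $(A_{j'},B_{j'})$ respectively, and these two pairs are independent. The law of total covariance gives~\ref{couple:neg}.

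For~\ref{couple:var}, stop the process the first time that at most one index in $\{1,\dots,\ell\}$ is undecided. Every earlier move involves two indices in this set, so at that time $\sum_{j\le\ell}z_j=\sum_{j\le\ell}v_j$. Let $\E'$ denote expectation given the history up to that time, and let $D=\sum_{j\le\ell}(Y_j-v_j)$. If no index in the set is undecided, then $D=0$. Otherwise let $q$ be the undecided one. Then $D=Y_q-z_q$ and $\E'Y_q=z_q$. Since the mean minimizes the expected squared distance,
\[
\E'D^2\le\E'(Y_q-y)^2=y^2+\E'\big[Y_q(Y_q-2y)\big]\le y^2+\sum_{j\le\ell}\E'\big[Y_j(Y_j-2y)_+\big].
\]
The final bound holds in both cases. Taking expectations proves~\ref{couple:var}.
\end{proof}

Until further notice, we condition on the order chosen in Step~1. Let $\calF_k$ denote all the randomness used for machines $1,\dots,k$.

\begin{claim}\label{claim:clocks}
Given $\calF_{k-1}$, each $T_{kj}$ has distribution $\Exp(x_{kj})$. Moreover, for $j\ne j'$ and bounded functions $f,f'$ that are both nondecreasing or both nonincreasing,
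\[
\Cov\big(f(T_{kj}),f'(T_{kj'})\mid\calF_{k-1}\big)\le0.
\]
\end{claim}

\begin{proof}
Condition on $\calF_{k-1}$. The first statement follows from~\ref{couple:law} and the way $T_{kj}$ is drawn. For the second, we may assume $x_{kj},x_{kj'}>0$, and that $f$ and $f'$ are nondecreasing. The level sets of $g_{kj}$ are intervals, and the interval of a larger value lies further to the left. Hence $\bar f(w):=\E[f(T_{kj})\mid Y_{kj}=w]$ is nonincreasing in $w$. The same holds for the corresponding function $\bar f'$. The two clocks are drawn independently given the $Y$'s. So their covariance in the claim equals $\Cov(\bar f(Y_{kj}),\bar f'(Y_{kj'}))$, which is at most $0$ by~\ref{couple:neg}.
\end{proof}

By the first statement, the clocks $T_{1j},\dots,T_{mj}$ of one job are independent exponentials with total rate $1$. The smallest is almost surely unique, and it is $T_{ij}$ with probability $x_{ij}$. This proves Property~\ref{prop:marginal}.

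Now fix a machine $i$. We may ignore jobs with $x_{ij}=0$. Let $Z^k_j=\E[X_{ij}\mid\calF_k]$ and $\Delta^k_j=Z^k_j-Z^{k-1}_j$, so that $Z^0_j=x_{ij}$ and $Z^m_j=X_{ij}$. Given $\calF_k$, the remaining clocks of $j$ are independent exponentials with total rate $\rho=\sum_{k'>k}x_{k'j}$. Therefore
\begin{equation}\label{eq:Z}
Z^k_j=\begin{cases}
\dfrac{x_{ij}}{\rho}\Big(1-\exp\big(-\rho\min_{k'\le k}T_{k'j}\big)\Big)&\text{if }k<i,\\[2ex]
\one\big[T_{ij}<T_{k'j}\text{ for all }k'\le k,\ k'\ne i\big]\cdot e^{-\rho T_{ij}}&\text{if }k\ge i.
\end{cases}
\end{equation}
Given $\calF_{k-1}$, the variable $Z^k_j$ is a function of $T_{kj}$ alone. It is nondecreasing if $k\ne i$, and nonincreasing if $k=i$. Claim~\ref{claim:clocks} thus gives
\begin{equation}\label{eq:cross}
\E[\Delta^k_j\Delta^k_{j'}]\le0\qquad\text{for all }k\text{ and all }j\ne j'.
\end{equation}
Martingale increments at different steps are orthogonal, so $\Cov(X_{ij},X_{ij'})=\sum_k\E[\Delta^k_j\Delta^k_{j'}]\le0$. This proves Property~\ref{prop:negative}.

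\paragraph{Proof of Property~\ref{prop:variance}.}
For $b,r\ge0$ with $b+r<1$, and for $t\ge0$, define
\[
\Psi(b,r;t):=1-\int_0^1\min\{u^r,t\}\dd u+(1-b-r)\,\frac{b}{2-b}.
\]

\begin{lemma}\label{lem:fixed-order}
For a fixed order of the machines, every prefix $P$ of $i$ and every $y\ge0$ satisfy
\[
\Var\Big(\sum_{j\in P}p_{ij}X_{ij}\Big)\le y^2+\sum_{j\in P:\,x_{ij}>0}x_{ij}\,p_{ij}^2\,\Psi\Big(b_{ij},r_{ij};\frac{2y}{p_{ij}}\Big).
\]
\end{lemma}

\begin{proof}
Write $p_j=p_{ij}$, $x_j=x_{ij}$ and $t_j=2y/p_j$. Let $U_j=Z^{i-1}_j$ and $V_j=Z^i_j$ be the conditional probabilities that $j$ goes to $i$, just before and just after the turn of $i$. By orthogonality, the variance equals
\[
\sum_{k=1}^m\E\Big(\sum_{j\in P}p_j\Delta^k_j\Big)^2 .
\]
By~\eqref{eq:cross}, the terms with $k\ne i$ add up to at most
\[
\sum_{j\in P}p_j^2\sum_{k\ne i}\E(\Delta^k_j)^2=\sum_{j\in P}p_j^2\Big(x_j-x_j^2-\big(\E V_j^2-\E U_j^2\big)\Big).
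\]
For $k=i$, note that $p_jV_j=g_{ij}(T_{ij})=Y_{ij}$. Applying~\ref{couple:var} conditionally on $\calF_{i-1}$ bounds this term by $y^2+\sum_{j\in P}p_j^2\,\E[V_j(V_j-t_j)_+]$. We add the two bounds and use $\E U_j=x_j$ and $V-(V-t)_+=\min\{V,t\}$. The variance is at most
\begin{equation}\label{eq:per-job}
y^2+\sum_{j\in P}p_j^2\Big(x_j-\E\big[V_j\min\{V_j,t_j\}\big]+\Var U_j\Big).
\end{equation}

It remains to evaluate the terms of one job, whose indices we drop. The variables $R\sim\Exp(b)$ and $T\sim\Exp(x)$ are independent, and $V=\one[T<R]\,e^{-rT}$. Since $x+b+r=1$, the substitution $u=e^{-\tau}$ gives
\[
\E\big[V\min\{V,t\}\big]=\int_0^\infty xe^{-x\tau}e^{-b\tau}e^{-r\tau}\min\{e^{-r\tau},t\}\dd\tau=x\int_0^1\min\{u^r,t\}\dd u.
\]
By~\eqref{eq:Z}, $U=\frac{x}{1-b}\big(1-e^{-(1-b)R}\big)$. We have $\E e^{-(1-b)R}=b$ and $\E e^{-2(1-b)R}=\frac b{2-b}$, so
\[
\Var U=\frac{x^2}{(1-b)^2}\Big(\frac b{2-b}-b^2\Big)=x^2\,\frac{b}{2-b}.
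\]
Hence the bracket in~\eqref{eq:per-job} equals $x\,\Psi(b,r;t)$.
\end{proof}

We now remove the conditioning on the order. The mean load is the same for both orders, so the variance is the average of the two conditional variances. Reversal interchanges $b_{ij}$ and $r_{ij}$. Thus Property~\ref{prop:variance} follows from Lemma~\ref{lem:fixed-order} and the next lemma, which is proved in Appendix~\ref{app:estimates}.

\begin{lemma}\label{lem:phi}
For all $b,r\ge0$ with $b+r<1$ and all $t\ge0$, we have $\frac12\big(\Psi(b,r;t)+\Psi(r,b;t)\big)\le\phi(t)$.
\end{lemma}

Properties~\ref{prop:marginal} and~\ref{prop:negative} hold for each order, and hence for the random order. This completes the proof of Theorem~\ref{thm:rounding}.

\section{Scheduling Algorithm Based on Prefix LP}\label{sec:algorithm}

An instance consists of sizes $p_{ij}\in\Z_{>0}\cup\{\infty\}$ and weights $w_{ij}\in\Z_{\ge0}$. Let $J_i=\{j:p_{ij}<\infty\}$, and assume that every job lies in some $J_i$. Order $J_i$ by nonincreasing Smith ratio $\sigma_{ij}=w_{ij}/p_{ij}$, breaking ties arbitrarily. Given an assignment, it is optimal for each machine to process its jobs in this order~\cite{Smi56}.

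Consider a nonempty prefix $P$ of $i$, with last job $j$. Let $c_{iP}=\sigma_{ij}-\sigma_{ij'}$, where $j'$ is the job after $j$ in $J_i$, and let $c_{iP}=\sigma_{ij}$ if there is no such job. Then $c_{iP}\ge0$ and $\sigma_{ij}=\sum_{P\ni j}c_{iP}$. For a fractional or integral assignment $x$, define
\[
L_{iP}(x)=\sum_{j\in P}x_{ij}p_{ij},\qquad Q_{iP}(x)=\sum_{j\in P}x_{ij}p_{ij}^2.
\]
Sums over $P$ below range over the nonempty prefixes of $i$.

\begin{observation}\label{obs:cost}
An integral assignment $X$ has cost $\frac12\sum_{i,P}c_{iP}\big(L_{iP}(X)^2+Q_{iP}(X)\big)$.
\end{observation}

\begin{proof}
Write $\preceq$ for the order on $J_i$. Machine $i$ pays $\sum_{j'\preceq j}\sigma_{ij}\,p_{ij}p_{ij'}X_{ij}X_{ij'}$. Substitute $\sigma_{ij}=\sum_{P\ni j}c_{iP}$. The coefficient of $c_{iP}$ is then the sum of $p_{ij}p_{ij'}X_{ij}X_{ij'}$ over pairs $j'\preceq j$ in $P$. This equals $\frac12(L_{iP}(X)^2+Q_{iP}(X))$.
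\end{proof}

For a level $h\ge0$, define the following affine function of $x$:
\[
\Lambda_{iP}(x,h):=2h\,L_{iP}(x)-h^2+Q_{iP}(x)+\sum_{j\in P}x_{ij}(p_{ij}-h)_+^2.
\]

\begin{observation}[cf.~\cite{TX26}]\label{obs:level}
For integral $X$ and every $h\ge0$, we have $\Lambda_{iP}(X,h)\le L_{iP}(X)^2+Q_{iP}(X)$.
\end{observation}

\begin{proof}
Let $L=L_{iP}(X)$. Then $(L-h)_+\ge\sum_{j\in P}X_{ij}(p_{ij}-h)_+$. Squaring gives $(L-h)^2\ge\sum_{j\in P}X_{ij}(p_{ij}-h)_+^2$. Now use $L^2=2hL-h^2+(L-h)^2$.
\end{proof}

Let $\eps=1/4000$ and $N=\max_i\sum_{j\in J_i}p_{ij}$. Let $H$ consist of $0$ and all numbers $\eps(1+\eps)^k\le N$ with $k\in\Z_{\ge0}$. The \emph{prefix LP} is
\begin{align}
\min\quad\frac12\sum_{i,P}c_{iP}\,&z_{iP}\label{lp:obj}\\
z_{iP}&\ge\Lambda_{iP}(x,h)&&\text{for all $i$, $P$ and $h\in H$},\label{lp:level}\\
\sum_{i:\,j\in J_i}x_{ij}&=1&&\text{for all }j\in J,\label{lp:assign}\\
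x_{ij}&\ge0&&\text{for all $i\in M$ and $j\in J_i$}.\label{lp:nonneg}
\end{align}
Since $|H|=O(\log(N+1))$, the LP has polynomial size. By Observations~\ref{obs:cost} and~\ref{obs:level}, its value is at most the cost of an optimal schedule.

\subsection{Comparison with the Algorithm of Im and Li}

The algorithm of~\cite{IL23} uses the starting times in a time-indexed LP solution. They determine both the groups and the order on each machine, and the analysis bounds the expected completion time of each job. Our algorithm uses only the fractions $x_{ij}$ and the Smith orders, and our analysis proceeds prefix by prefix. It bounds the total cost, and gives no guarantee for an individual job. Like the algorithm of~\cite{IL23}, and unlike that of~\cite{Li25}, ours never compares the sizes or weights of a job on two different machines.

\subsection{Formal Description of Scheduling Algorithm}

\noindent{\bf Step 1: Solving the LP.}\ Compute an optimal solution $(x,z)$ of the prefix LP.

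\medskip
\noindent{\bf Step 2: Applying Theorem~\ref{thm:rounding}.}\ Round $x$ to an integral assignment $X$, using the sizes $p_{ij}$ and the Smith order of each $J_i$.

\medskip
\noindent{\bf Step 3: Sequencing.}\ Process the jobs assigned to each machine in its Smith order, with no idle time.

\section{Analysis of Scheduling Algorithm}\label{sec:analysis}

Throughout this section, let
\[
\alpha=1.285,\qquad \kappa=1.084,\qquad \lambda=0.056.
\]
These constants satisfy
\begin{equation}\label{eq:constants}
\frac{\kappa^2}4+\lambda\alpha=0.365724\le0.366225=\alpha(\alpha-1).
\end{equation}
The following claim compares the variance charged to a job with what the LP pays for it.

\begin{claim}\label{claim:pointwise}
For every $w\ge0$, we have $\phi(\kappa w)\le\alpha-1+\alpha(1-w)_+^2+\lambda w$.
\end{claim}

\begin{proof}
Let $B-St$ be one of the five affine functions in~\eqref{eq:phi}, and put $C=\lambda+\kappa S$. We must show that $B\le\alpha-1+\alpha(1-w)_+^2+Cw$. For every $w\ge0$,
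\[
\alpha(1-w)_+^2+Cw\ge C+\alpha(1-w)_+^2-C(1-w)_+\ge C-\frac{C^2}{4\alpha}.
\]
So it suffices that $B\le\alpha-1+C-C^2/(4\alpha)$. The table verifies this in all five cases; its last row is rounded down.
\[
\begin{array}{c|ccccc}
S&0.9&0.7&0.39&0.26&0\\
B&1.086&0.965&0.717&0.6&0.34\\
C&1.0316&0.8148&0.47876&0.33784&0.056\\ \hline
\alpha-1+C-C^2/(4\alpha)&1.1095&0.9706&0.7191&0.6006&0.3403
\end{array}
\]
\end{proof}

\begin{lemma}\label{lem:prefix}
Let $x$ be any fractional assignment, and let $X$ be obtained from it by Theorem~\ref{thm:rounding}. For every machine $i$ and prefix $P$, the level $h=L_{iP}(x)/\alpha$ satisfies
\[
\E\big[L_{iP}(X)^2+Q_{iP}(X)\big]\le\alpha\,\Lambda_{iP}(x,h).
\]
\end{lemma}

\begin{proof}
Write $L=L_{iP}(x)=\alpha h$ and $Q=Q_{iP}(x)$, and let $F=\sum_{j\in P}x_{ij}(p_{ij}-h)_+^2$. Apply Property~\ref{prop:variance} with $y=\kappa h/2$, and then Claim~\ref{claim:pointwise} with $w=h/p_{ij}$. This gives
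\begin{align*}
\Var L_{iP}(X)&\le\frac{\kappa^2h^2}4+\sum_{j\in P}x_{ij}\Big((\alpha-1)p_{ij}^2+\alpha(p_{ij}-h)_+^2+\lambda hp_{ij}\Big)\\
&=\Big(\frac{\kappa^2}4+\lambda\alpha\Big)h^2+(\alpha-1)Q+\alpha F\\
&\le\alpha(\alpha-1)h^2+(\alpha-1)Q+\alpha F,
\end{align*}
where the last step is~\eqref{eq:constants}. By Property~\ref{prop:marginal},
\begin{align*}
\E\big[L_{iP}(X)^2+Q_{iP}(X)\big]&=L^2+Q+\Var L_{iP}(X)\\
&\le\alpha^2h^2+\alpha(\alpha-1)h^2+\alpha Q+\alpha F\\
&=\alpha\big(2hL-h^2+Q+F\big)=\alpha\,\Lambda_{iP}(x,h).\qedhere
\end{align*}
\end{proof}

The level in Lemma~\ref{lem:prefix} need not belong to $H$. The next claim shows that this costs little.

\begin{claim}\label{claim:grid}
If $(x,z)$ is feasible for the prefix LP and $0\le h\le L_{iP}(x)$, then $z_{iP}\ge(1-2\eps)\Lambda_{iP}(x,h)$.
\end{claim}

\begin{proof}
Write $L=L_{iP}(x)$, so that $h\le L\le N$. Let $h'$ be the largest element of $H$ that is at most $h$. Lowering the level from $h$ to $h'$ decreases only the first term of $\Lambda_{iP}$. Hence
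\[
z_{iP}\ge\Lambda_{iP}(x,h')\ge\Lambda_{iP}(x,h)-2(h-h')L.
\]
Since $h\le L$, we have $\Lambda_{iP}(x,h)\ge hL+Q_{iP}(x)$. If $h\ge\eps$, then $(h-h')L\le\eps hL$. If $h<\eps$, then $(h-h')L\le\eps L\le\eps Q_{iP}(x)$, because all sizes are at least $1$. In both cases $(h-h')L\le\eps\Lambda_{iP}(x,h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Observation~\ref{obs:cost}, Lemma~\ref{lem:prefix} and Claim~\ref{claim:grid}, the expected cost of the schedule is at most
\[
\frac{\alpha}{1-2\eps}\cdot\frac12\sum_{i,P}c_{iP}z_{iP}.
\]
We have $\alpha/(1-2\eps)=1.285/0.9995<1.2857<9/7$, and the value of the LP is at most the optimum. All three steps of the algorithm take polynomial time.
\end{proof}

\appendix

\section{Missing Proof in Section~\ref{sec:rounding}}\label{app:estimates}

We prove Lemma~\ref{lem:phi}. Fix $b$ and $r$, let $s=b+r<1$, and put
\[
\bar\Psi(t)=\tfrac12\big(\Psi(b,r;t)+\Psi(r,b;t)\big).
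\]
The function $\bar\Psi$ is convex, since $\min\{u^r,t\}$ is concave in $t$. It is constant for $t\ge1$. We will show that
\begin{equation}\label{eq:five}
\bar\Psi(0)\le1.086,\quad\bar\Psi(0.6)\le0.545,\quad\bar\Psi(0.8)\le0.405,\quad\bar\Psi(0.9)\le0.366,\quad\bar\Psi(1)\le0.34.
\end{equation}
This suffices. Match the first four affine functions in~\eqref{eq:phi} with the intervals $[0,0.6]$, $[0.6,0.8]$, $[0.8,0.9]$ and $[0.9,1]$, in this order. By~\eqref{eq:five}, each function is at least $\bar\Psi$ at both ends of its interval. By convexity, it is at least $\bar\Psi$ on the whole interval. The constant $0.34$ covers $t\ge1$.

For $t\in[0,1]$ and $r>0$, let
\[
G(r,t):=t-\int_0^1\min\{u^r,t\}\dd u=\int_0^tw^{1/r}\dd w=\frac{r}{1+r}\,t^{1+1/r},
\]
and let $G(0,t)=0$. Then
\begin{equation}\label{eq:psibar}
\bar\Psi(t)=1-t+\frac12\left(G(r,t)+G(b,t)+(1-s)\Big(\frac r{2-r}+\frac b{2-b}\Big)\right).
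\end{equation}

\paragraph{The points $t<1$.}
Suppose that $\ell\ge0$ satisfies $G(r',t)\le\ell r'$ for all $r'\ge0$. We have $\frac r{2-r}+\frac b{2-b}\le\frac s{2-s}$. With $q=2-s$, the large bracket in~\eqref{eq:psibar} is therefore at most
\[
\ell s+\frac{s(1-s)}{2-s}=2\ell+3-(1+\ell)q-\frac2q\le\big(\sqrt{2+2\ell}-1\big)^2,
\]
by the inequality of arithmetic and geometric means. Thus
\begin{equation}\label{eq:ell}
\bar\Psi(t)\le1-t+\tfrac12\big(\sqrt{2+2\ell}-1\big)^2.
\end{equation}
For $t=0$ we take $\ell=0$ and get $\bar\Psi(0)\le1+\frac12(\sqrt2-1)^2<1.086$.

For $0<t<1$, let $\theta=\ln(1/t)$, and choose any $\gamma>0$. The tangent to the exponential function at $1-\gamma^2$ gives $e^{\theta/r'}\ge e^{1-\gamma^2}(\gamma^2+\theta/r')$ for $r'>0$. By Cauchy--Schwarz,
\[
(1+r')\,e^{\theta/r'}\ge e^{1-\gamma^2}\big(\gamma+\sqrt\theta\big)^2=:K.
\]
Hence $G(r',t)/r'=t/\big((1+r')e^{\theta/r'}\big)\le t/K$, and any $\ell\ge t/K$ is admissible. We use the following values.
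\[
\begin{array}{c|c|c|c|c|c|c}
t&\gamma&e^{1-\gamma^2}\ge&\sqrt\theta\ge&K\ge&\ell&\tfrac12(\sqrt{2+2\ell}-1)^2\le\\ \hline
0.6&0.7&1.665&0.7147&3.332&0.181&0.145\\
0.8&0.8&1.433&0.4723&2.319&0.345&0.205\\
0.9&0.85&1.3198&0.3245&1.820&0.495&0.266
\end{array}
\]
Together with~\eqref{eq:ell}, these give the three middle bounds in~\eqref{eq:five}.

\paragraph{The point $t=1$.}
Let $\pi=br\in[0,s^2/4]$. By~\eqref{eq:psibar},
\[
2\bar\Psi(1)=\frac{s+2\pi}{1+s+\pi}+(1-s)\,\frac{2s-2\pi}{4-2s+\pi}.
\]
For fixed $s$, the derivative of the right side with respect to $\pi$ is
\[
\frac{2+s}{(1+s+\pi)^2}-\frac{2(1-s)(4-s)}{(4-2s+\pi)^2}.
\]
This is nonnegative. Indeed,
\[
\frac{4-2s+\pi}{1+s+\pi}=1+\frac{3(1-s)}{1+s+\pi}\ge1+\frac{2(1-s)}{2+s}=\frac{4-s}{2+s},
\]
and $\frac{(4-s)^2}{2+s}\ge2(1-s)(4-s)$, because $4-s\ge2(1-s)(2+s)$. So for fixed $s$, the value $\bar\Psi(1)$ is largest when $b=r=\xi:=s/2$. In that case
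\[
\bar\Psi(1)=\frac \xi{1+\xi}+\frac{(1-2\xi)\xi}{2-\xi}=\frac{3\xi-2\xi^2-2\xi^3}{2+\xi-\xi^2}.
\]
This is at most $0.34=17/50$, since for $\xi\ge0$
\begin{align*}
17(2+\xi-\xi^2)-50(3\xi-2\xi^2-2\xi^3)&=100\xi^3+83\xi^2-133\xi+34\\
&=\Big(\xi-\frac49\Big)^2\Big(100\xi+\frac{1547}9\Big)+\frac \xi{27}+\frac{34}{729}>0.
\end{align*}
This proves~\eqref{eq:five}, and with it Lemma~\ref{lem:phi}.\qed

\section{Integrality Gap of the Rectangle LP}\label{app:rectangle}

The rectangle LP has a variable $x_{ijs}\ge0$ for each machine $i$, each job $j\in J_i$ and each integer starting time $s\ge0$ within a sufficiently long time horizon. It minimizes $\sum_{i,j,s}w_{ij}(s+p_{ij})x_{ijs}$ subject to two constraints. First, $\sum_{i,s}x_{ijs}=1$ for every job $j$. Second, for every machine $i$ and time $\tau$, the sum of $x_{ijs}$ over all $j$ and $s$ with $s<\tau\le s+p_{ij}$ is at most $1$.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
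Take a feasible solution, and let $x_{ij}=\sum_sx_{ijs}$. Since $w_{ij}=p_{ij}\sum_{P\ni j}c_{iP}$, the value of the solution is $\frac12\sum_{i,P}c_{iP}z_{iP}$, where
\[
z_{iP}:=\sum_{j\in P}\sum_sx_{ijs}\cdot2p_{ij}(s+p_{ij})=Q_{iP}(x)+\sum_{j\in P}\sum_sx_{ijs}\int_s^{s+p_{ij}}2\tau\dd\tau.
\]
Fix $h\ge0$, and write $2\tau=2h-2(h-\tau)_++2(\tau-h)_+$. We bound the contribution of each term.
\begin{itemize}
\item The first contributes exactly $2hL_{iP}(x)$.
\item The second contributes at least $-\int_0^h2(h-\tau)\dd\tau=-h^2$, by the second constraint.
\item The third contributes at least $\sum_{j\in P}x_{ij}(p_{ij}-h)_+^2$, because $s\ge0$.
\end{itemize}
So $z_{iP}\ge\Lambda_{iP}(x,h)$ for every $h\ge0$. By Observation~\ref{obs:cost} and Lemma~\ref{lem:prefix}, rounding $x$ with Theorem~\ref{thm:rounding} gives a schedule whose expected cost is at most $1.285$ times the value of the solution.
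\end{proof}

\end{document}
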